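# Large non-radial solutions of the focusing cubic NLS in three dimensions: asymptotic velocities and decay of the bound part

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tao proved that a radial $H^1$-bounded solution of the focusing cubic Schrödinger equation on $\mathbb R^3$ splits into a free wave, a smooth part with $\nabla^k$-bounds $\langle x\rangle^{-3/2-k+\delta}$, and an error tending to zero in $\dot H^1$. We remove the symmetry assumption and the loss $\delta$. The bound part decays away from boundedly many points, and these points have asymptotic velocities. For a larger class of nonlinearities we prove scattering outside finitely many rays, which is the weak soliton resolution conjecture of Hassell, Jia and Wu.

## 1. Introduction

We study solutions $u\in C([0,\infty);H^1(\mathbb R^3))$ of

$$iu_t+\Delta u=F(u),\qquad \sup_{t\ge0}\|u(t)\|_{H^1}\le E, \tag{1.1}$$

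where $E$ is arbitrary. The main case is $F(u)=-|u|^2u$.

### Previous results

* For the cubic equation with **radial** data, Tao [T1] proved $u=e^{it\Delta}u_++u_b+o_{\dot H^1}(1)$ with $|\nabla^ku_b|\lesssim\langle x\rangle^{-3/2-k+\delta}$ for $k\le K$. Here $u_b$ depends on $K$ and $\delta>0$. He suggested that for general data the bound part should be smooth and decay away from boundedly many points. He left open whether their velocities stabilize.
* Liu and Soffer [LS] treat **radial** data in a weighted space, for many interactions including the cubic one. They obtain an $o_{H^1}(1)$ error and a smooth weakly localized part $\phi$ with $\|(x\cdot\nabla)^k\phi\|_2\lesssim1$. In that setting such bounds already give the exponent $3/2$.
* In dimensions **at least five**, Tao [T2] obtained a non-radial decomposition into a free wave and boundedly many translates of elements of a compact subset of $H^1$. It does not give asymptotic velocities, and the proof does not apply in dimension three.
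* In dimension three, Hassell, Jia and Wu [HJW, Conjecture 1.6] conjectured scattering outside finitely many rays, for a class of mixed nonlinearities. They proved it for $H^2$ data **assuming** that $u$ is small outside thin cones around finitely many rays. Jia [J] proved the corresponding statement for the $\dot H^{1/2}$-critical equation in dimensions at least five.

### New results

Let $d_H$ denote Hausdorff distance.

**Theorem 1.** *Let $F(u)=-|u|^2u$. There are constants $J$ and $C_k$ $(k\ge0)$, depending only on $E$ and $k$, with the following property. For every solution of (1.1) there are $u_+\in H^1$ and distinct $v_1,\dots,v_{J_0}\in\mathbb R^3$, with $0\le J_0\le J$, such that as $t\to\infty$*

$$u(t,x)=e^{it\Delta}u_+(x)+\sum_{j=1}^{J_0}e^{iv_j\cdot x/2}\big(b_j(t,x)+r_j(t,x)\big)+o_{H^1}(1).$$

*For large $t$ there are nonempty sets $S_j(t)\subset\mathbb R^3$ of at most $J$ points such that:*

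**(a)** *$\max_{q\in S_j(t)}|q-v_jt|=o(t)$, and for each $T\ge1$,*
$$\limsup_{t\to\infty}\sup_{0\le s\le T}d_H\big(S_j(t+s),\,S_j(t)+sv_j\big)\le C_0\sqrt T;$$

**(b)** *for all $k\ge0$ and all $x$,*
$$|\nabla^kb_j(t,x)|\le C_k\,\langle\operatorname{dist}(x,S_j(t))\rangle^{-3/2-k};$$

**(c)** *$\|b_j(t)\|_{H^1}+\|r_j(t)\|_{H^1}\le C_0$ and $\|r_j(t)\|_{\dot H^1}\to0$.*

The space $\dot H^1$ is not Galilean invariant, so each error $r_j$ is measured in the rest frame of its cluster.

For radial $u$, the radial Sobolev inequality confines the points constructed in Section 3 to a ball of radius $C(E)$. Then there is at most one cluster, and it is at rest. Averaging over rotations gives the main theorem of [T1] with $\delta=0$, and with one function $u_b$ for all $k$.

The second theorem allows any nonlinearity of the form

$$F(z)=V(|z|^2)z,\quad V\in C^1([0,\infty);\mathbb R),\quad |F'(z)|\lesssim|z|^2+|z|^{p-1},\quad 3\le p<5. \tag{F}$$

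**Theorem 2.** *Assume (F). There is $\mathfrak m_0=\mathfrak m_0(E,F)>0$ with the following property. For every solution of (1.1) there are $u_+\in H^1$, finitely many distinct velocities $v_j$, and masses $\mathfrak m_j\ge\mathfrak m_0$ such that*

$$t^3|u(t,ty)|^2\,dy\ \longrightarrow\ \tfrac18|\hat u_+(y/2)|^2\,dy+\sum_j\mathfrak m_j\delta_{v_j}$$

*against bounded continuous functions, where the Fourier transform is unitary. Moreover, for every $\varepsilon>0$,*

$$\|u(t)-e^{it\Delta}u_+\|_{L^2(\{x:\ |x-v_jt|\ge\varepsilon t\ \text{for all }j\})}\to0.$$

The nonlinearities of [HJW] satisfy (F), and conservation of mass and energy bounds all their $H^1$ solutions. So Theorem 2 and time reversal prove their Conjecture 1.6, for all $H^1$ data.

We do not prove that $r_j\to0$ in $L^2$, or that the $b_j$ are solitons.

### Method and credit

There are two main steps.

1. We maximize a penalized half-space moment of the mass. The maximizing plane automatically avoids the concentration points, so the virial identity makes the moment almost convex along every line in spacetime (Sections 4 and 5).
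2. We enclose the concentration points in neighbourhoods adapted to the gaps between them. Seen from outside, every source lies in one direction or is weakened by dispersion. This controls waves travelling between the points (Section 7).

The incoming/outgoing splitting comes from [T1], and the double Duhamel argument from [CKSTT, T2]. Convex weights adapted to clusters are inspired by $N$-body scattering [G, D]. The passage from velocities to scattering in cones is in the spirit of [HJW]. Zhang [Z] proves an analogue of Theorem 2 for mass-critical blow-up. One-dimensional marginals of the mass also appear in the blow-up paper [X].

## 2. Preliminaries

Sections 2–4 assume (F). Implicit constants depend only on $E$, $F$ and the exponents involved, unless stated otherwise.

Put $\mathcal L=i\partial_t+\Delta$ and $D=-i\nabla$. Fix a smooth radial $\varphi$ with $1_{|x|\le1}\le\varphi\le1_{|x|\le2}$. For dyadic $N$ let $P_{\le N}=\varphi(D/N)$, $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$.

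We use the following standard facts.

* The dispersive estimate $\|e^{i\tau\Delta}f\|_q\lesssim|\tau|^{-3(1/2-1/q)}\|f\|_{q'}$ for $2\le q\le\infty$.
* The endpoint Strichartz estimate $\|e^{it\Delta}f\|_{L^2_tL^6_x}\lesssim\|f\|_2$ and its dual [KT].
* The local theory [C, Chapter 4]. Solutions in $L^\infty_tH^1$ are unique and continuous in $H^1$, and $\|u\|_{L^2(I;W^{1,6})}\lesssim1$ when $|I|\le1$. Recall that $W^{1,6}\subset L^\infty$.
* Bourgain's bilinear estimate, in the form [CKSTT, Lemma 3.4]:
$$\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^2_{t,x}}\lesssim\|f\|_{\dot H^{3/4}}\|g\|_{\dot H^{-1/4}}. \tag{2.1}$$

By Arzelà–Ascoli, any sequence of solutions bounded by $E$, on intervals exhausting $\mathbb R$, has a subsequence converging to a solution. The convergence is in $C_{\rm loc}(\mathbb R;L^{p+1}_{\rm loc})$, and weakly in $H^1$ at each time.

Define
$$\|f\|_{Y(\Omega)}=\sup_{x\in\Omega}\|f\|_{L^{p+1}(B(x,1))},\qquad Y=Y(\mathbb R^3).$$
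Suppose $\|f\|_{H^1}\lesssim1$ and put $a=\|f\|_{Y(\Omega)}$. Cover $\Omega$ by boundedly overlapping unit balls centred in $\Omega$, and apply Sobolev's inequality on each. This gives

$$\int_\Omega|f|^q\lesssim a^{q-2}\quad(2\le q\le p+1), \tag{2.2}$$

and hence

$$\|F(f)\|_{L^1(\Omega)}\lesssim a,\qquad \|F(f)\|_{L^{6/5}(\Omega)}+\|F(f)\|_{L^{(p+1)/p}(\Omega)}\lesssim a^{4/3}. \tag{2.3}$$

Use the dispersive estimate with $q=p+1$, and also the geometric mean of the cases $q=6,\infty$. For $|\chi|\le1_\Omega$ we get

$$\|e^{i\tau\Delta}(\chi F(f))\|_Y\le\kappa(\tau)a^{7/6},\qquad \kappa(\tau)=C\min\big(|\tau|^{-\frac32+\frac3{p+1}},|\tau|^{-\frac54}\big)\in L^1(\mathbb R). \tag{2.4}$$

Since $\|F(u)\|_1\lesssim1$, Duhamel's formula shows that $e^{-it\Delta}u(t)$ has a weak $H^1$ limit $u_+$. With the integral converging weakly,
$$w(t):=u(t)-e^{it\Delta}u_+=i\int_t^\infty e^{i(t-s)\Delta}F(u(s))\,ds.$$
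For some $C_*=C_*(E,F)$, the function $e^{i(t-s)\Delta}u(s)$ lies within $C_*|t-s|^{-1/2}$ in $L^\infty$ of $e^{it\Delta}u(0)$ if $s<t$, and of $e^{it\Delta}u_+$ if $s>t$. Thus

$$\|e^{i(t-s)\Delta}u(s)\|_\infty\le h_0(t)+C_*|t-s|^{-1/2}, \tag{2.5}$$

where $h_0(t)=\|e^{it\Delta}u(0)\|_\infty+\|e^{it\Delta}u_+\|_\infty$ satisfies $\|h_0\|_{L^2}\lesssim1$.

## 3. Concentration points

Let $\mathcal K$ be the set of solutions $U$ on $\mathbb R$, bounded by $E$ in $H^1$, such that $\|e^{i\tau\Delta}U(s)\|_\infty\le C_*|\tau|^{-1/2}$ for all $s,\tau$. It is translation invariant and compact for the convergence above. Free $H^1$ waves tend to zero in $L^6$, so $\mathcal K$ contains every limit of $u(t_i+\cdot,x_i+\cdot)$ with $t_i\to\infty$.

**Lemma 3.1.** *There is $\eta>0$ such that $U\in\mathcal K$ and $\|U(0)\|_Y\le\eta$ imply $U=0$.*

*Proof.* Let $a(t)=\|U(t)\|_Y$. Duhamel's formula from $\mp\infty$ and (2.4) give, for both signs,
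$$a(t)\le\int_0^\infty\kappa(\tau)a(t\mp\tau)^{7/6}\,d\tau.$$
Choose $\varepsilon$ with $\|\kappa\|_1(2\varepsilon)^{1/6}\le1/4$. Choose $A$ so that the range $\tau>A$ always contributes at most $\varepsilon$.

If $\eta$ is small enough, then $a\le\varepsilon$ on $[-A,A]$. Otherwise translation and compactness would give a nonzero solution vanishing at time $0$.

If $t\ge0$ and $a\le2\varepsilon$ on $[-A,t]$, then $a(t)\le3\varepsilon/2$. The same holds backwards in time. By continuity, $a\le2\varepsilon$ everywhere. Then $\sup a\le\frac14\sup a$, so $U=0$. ∎

Define the set of **cores** and the distance to it by
$$S(t)=\{q\in\mathbb Z^3:\|u(t)\|_{L^{p+1}(B(q,2))}>\eta\},\qquad d(t,x)=\operatorname{dist}(x,S(t)),$$
with $d=\infty$ if $S(t)$ is empty. Interpolation with $L^6$ shows that each core satisfies $\int_{B(q,2)}|u(t)|^2\ge\mathfrak m_0$, for some $\mathfrak m_0(E,F)>0$. Hence $\#S(t)\le J=J(E,F)$.

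**Lemma 3.2.** *For each $\varepsilon>0$ there is $R=R(\varepsilon,E,F)$ such that, for all large $t$,*
$$d(t,x)\ge R,\quad |s-t|\le1\quad\Longrightarrow\quad\|u(s)\|_{L^{p+1}(B(x,2))}\le\varepsilon.$$

*Proof.* Suppose not. For each $n$, take a limit of translates of a solution for which $R=n$ fails. We obtain $U_n\in\mathcal K$ with
$$\|U_n(0)\|_{Y(B(0,n-2))}\le\eta,\qquad \sup_{|s|\le1}\|U_n(s)\|_{L^{p+1}(B(0,2))}\ge\varepsilon.$$
A limit of the $U_n$ contradicts Lemma 3.1. ∎

Fix $\varepsilon_1\in(0,\eta]$ with $\varepsilon_1^{1/6}\|\kappa\|_1\le1/2$. The theorems are invariant under time translation, so we may assume that Lemma 3.2 holds with $\varepsilon_1$ for all $t\ge0$. Then either $S(t)$ is always empty, or it is never empty and

$$d_H(S(s),S(t))\lesssim1+|s-t|. \tag{3.1}$$

**Lemma 3.3.** *There is $h_1\ge0$ with $\|h_1\|_{L^2}\lesssim1$ such that, for all $R>0$,*

$$\alpha(t,R):=\|u(t)\|_{Y(\{d(t,\cdot)\ge R\})}\le CR^{-1/2}+h_1(t). \tag{3.2}$$

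*Proof.* Let $R$ be large and $d(t,x)\ge R$. We estimate Duhamel's formula from time $0$ on $B(x,1)$, writing $\tau=t-s$. For small fixed $c>0$, the range $\tau\ge cR$ contributes $O(R^{-1/2})$.

For $\tau\le cR$, put $\chi=\varphi(8(\cdot-x)/R)$. By (3.1), $\chi$ is supported where $d(s,\cdot)\ge R/2$. By (2.4) and Lemma 3.2, the source $\chi F(u(s))$ contributes at most $\varepsilon_1^{1/6}\kappa(\tau)\alpha(s,R/2)$.

One integration by parts in the Schrödinger kernel gives, on $B(x,1)$,
$$|e^{i\tau\Delta}((1-\chi)F(u(s)))|\lesssim\tau^{-1/2}R^{-1}\|F(u(s))\|_{W^{1,1}}\lesssim\tau^{-1/2}R^{-1}\big(1+\|u(s)\|_\infty^{(p-4)_+}\big).$$
Since $(p-4)_+<1$, the local $L^2_tL^\infty_x$ bound shows that this integrates to $O(R^{-1/2})$. Thus
$$\alpha(\cdot,R)\le Ch_0+CR^{-1/2}+\tilde\kappa*\alpha(\cdot,R/2),\qquad\|\tilde\kappa\|_1\le\tfrac12,$$
with $\tilde\kappa$ independent of $R$. Iterate until the radius is of order one. This gives (3.2) with $h_1=C\sum_{i\ge0}\tilde\kappa^{*i}*h_0$. ∎

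## 4. Almost convexity and the proof of Theorem 2

Fix a unit vector $e$. We use a renormalized version of $\int(e\cdot x-\beta)_+|u|^2dx$, namely
$$H(t,\beta)=\int\big[(e\cdot x-\beta)_+-(e\cdot x)_+\big]|u(0)|^2dx+2\int_0^t\!\!\int_{e\cdot x>\beta}\operatorname{Im}(\bar u\,\partial_eu)\,dx\,ds.$$
Local conservation of mass gives
$$H(t,\beta)-H(t,\beta')=\int\big[(e\cdot x-\beta)_+-(e\cdot x-\beta')_+\big]|u(t)|^2dx.$$
So $H$ is Lipschitz, $\partial_\beta^2H$ is the marginal of $|u|^2$ in direction $e$, and for $z>0$

$$H(t,\beta+z)+H(t,\beta-z)-2H(t,\beta)=\int(z-|e\cdot x-\beta|)_+|u(t)|^2dx. \tag{4.1}$$

Let $\psi\ge0$ be smooth and even, supported in $[-1,1]$, positive on $[-\frac12,\frac12]$, and of integral one. Put $\psi_R=R^{-1}\psi(\cdot/R)$ and $H_R=H*_\beta\psi_R$. The local conservation laws for mass and momentum give, for every $\sigma\in\mathbb R$,

$$(\partial_t+\sigma\partial_\beta)^2H_R=\int\psi_R(e\cdot x-\beta)\Big(|(2e\cdot D-\sigma)u|^2+\mathcal P(u)\Big)dx-\int\psi_R''(e\cdot x-\beta)|u|^2dx. \tag{4.2}$$

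Here $\mathcal P(u)=2|u|^2V(|u|^2)-2\int_0^{|u|^2}V$, which equals $-|u|^4$ in the focusing cubic case. By (2.2) and (3.2),

$$\mathcal N(t,R):=\int_{d(t,x)\ge R}|\mathcal P(u)|\,dx\lesssim R^{-1}+h_1(t)^2. \tag{4.3}$$

**Lemma 4.1.** *Let $f(t)=H(t,\beta_0+\sigma t)$, let $I\subset[0,\infty)$ be a compact interval, and let $R\ge1$. On $I$, the function $f$ exceeds its chord by at most*
$$C\Big(R+\frac{|I|^2}{R^3}+\frac{|I|}{R}\int_I\mathcal N(t,R)\,dt\Big).$$

*Proof.* Set
$$G(t)=\max_{z\in\mathbb R}\Big[H_R(t,\beta_0+\sigma t+z)-\frac{\mathfrak m_0z^2}{400R}\Big].$$
Since $H$ is Lipschitz, the maximum exists and $|G-f|\lesssim R$.

Let $z$ be a maximizer at time $t$ and put $\beta=\beta_0+\sigma t+z$. Comparing $z$ with $z\pm10R$ and using (4.1), we get
$$R\int_{|e\cdot x-\beta|\le8R}|u(t)|^2\le H_R(t,\beta+10R)+H_R(t,\beta-10R)-2H_R(t,\beta)\le\tfrac12\mathfrak m_0R.$$
So every core satisfies $|e\cdot q-\beta|\ge6R$, and the weight in (4.2) is supported where $d\ge R$. Therefore $G$ is touched from below at $t$ by a $C^2$ function whose second derivative at $t$ is at least $-g(t)$, where
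$$g(t)=C\big(R^{-3}+R^{-1}\mathcal N(t,R)\big).$$

By (4.2), all the functions in the maximum have second derivative at least $-C$. Hence $G$ is semiconvex, and $G''$ is a measure with nonnegative singular part. Its density is at least $-g$ almost everywhere, by the touching property. Thus $G''\ge-g$ in distributions, and $G$ exceeds its chord by at most $|I|\int_Ig$. ∎

Take $R=\langle|I|\rangle^{2/3}$. By (4.3) the error is $O(\langle|I|\rangle^{2/3})$. It follows that for $1\le s\le s'$,

$$\begin{aligned}\frac{f(t+s)-f(t)}s&\le\frac{f(t+s')-f(t)}{s'}+Cs^{-1/3},\\ \frac{f(t)-f(t-s)}s&\ge\frac{f(t)-f(t-s')}{s'}-Cs^{-1/3}\qquad(s'\le t).\end{aligned} \tag{4.4}$$

This is immediate for $s'\le2s$, and the errors sum geometrically under doubling.

**Asymptotic velocities.** By (4.4), $H(t,\sigma t)/t$ converges as $t\to\infty$. The convergence is locally uniform in $\sigma$. The second $\sigma$-derivative of this function is the $e$-marginal of
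$$\mu_t=t^3|u(t,ty)|^2dy.$$
Local conservation of mass gives $\mu_t(|y|\ge2A)\le C/A+o(1)$, so these measures are tight. Since $e$ is arbitrary, the Cramér–Wold theorem shows that $\mu_t$ converges to a measure $\mu$ against bounded continuous functions.

Consider the limit points of $q/t$ with $q\in S(t)$ and $t\to\infty$. They have size $O(1)$ by (3.1), and each is an atom of $\mu$ of mass at least $\mathfrak m_0$. Call them $v_1,\dots,v_{J_0}$. For large $t$,
$$S(t)=\bigsqcup_jS_j(t),\qquad S_j(t)\subset B(v_jt,o(t)).$$
By (3.1), each $S_j(t)$ is nonempty for all large $t$ and itself satisfies (3.1). In particular $J_0\le J$.

**Scattering away from the rays.** For bounded continuous $\chi$ we have the standard asymptotic formula
$$\chi(x/t)e^{it\Delta}u_+=e^{it\Delta}\chi(2D)u_++o_{L^2}(1).$$
Since $e^{-it\Delta}w(t)\rightharpoonup0$, the measures $t^3|w(t,ty)|^2dy$ converge to
$$\nu=\mu-\tfrac18|\hat u_+(y/2)|^2dy.$$
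Both assertions of Theorem 2 follow once we show that $\nu$ vanishes near each $y_0\notin\{v_j\}$.

Choose an orthonormal basis of vectors $e$ with $e\cdot(y_0-v_j)\ne0$ for all $j$. For each $e$, take $0\le\phi\in C_c^\infty(\mathbb R)$ equal to $1$ near $e\cdot y_0$ and to $0$ near every $e\cdot v_j$. The function $\mathcal V(t)=\int\phi(\sigma)H(t,\sigma t)\,d\sigma$ is Lipschitz. Integrating (4.2) in $\sigma$ and letting $R\to0$ gives
$$\mathcal V''(t)=\frac1t\int\phi(e\cdot x/t)\Big(|e\cdot(2D-x/t)u|^2+\mathcal P(u)\Big)dx+O_\phi(t^{-3}).$$
The $\mathcal P$ term is integrable in time by (4.3). So for small $\varepsilon$ and $\chi(y)=\varphi(2(y-y_0)/\varepsilon)$,
$$\int_1^\infty\|\chi(x/t)(2D-x/t)u(t)\|_2^2\,\frac{dt}t<\infty.$$

Choose $t_i\to\infty$ along which this norm tends to zero. The same norm of $e^{it\Delta}u_+$ tends to zero, by density and the identity $(2D-x/t)e^{it\Delta}=-t^{-1}e^{it\Delta}x$. Hence $f_i=\chi(x/t_i)w(t_i)$ satisfies
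$$\|(2D-y_0)f_i\|_2\le\varepsilon\|f_i\|_2+o(1).$$
Put $m(\xi)=\varphi((2\xi-y_0)/(2\varepsilon))$. Since $|1-m|\le|2\xi-y_0|/(2\varepsilon)$,
$$\|f_i\|_2\le2\|\chi(x/t_i)m(D)w(t_i)\|_2+o(1).$$

Insert the Duhamel formula for $w$, and split the source at $|z-y_0s|=8\varepsilon s$. On the outer part, the kernel of $\chi(x/t)m(D)e^{i(t-s)\Delta}$ is $O_{\varepsilon,M}(s^{-M})$ for every $M$, by non-stationary phase. On the inner part, (2.3) and (3.2) bound the $L^{6/5}$ norm of the source by $C_\varepsilon(s^{-2/3}+h_1(s))$, which lies in $L^2(1,\infty)$. By the dual Strichartz estimate, $f_i\to0$. Thus $\int\chi^2d\nu=0$, and Theorem 2 is proved. ∎

## 5. The clusters move slowly in their rest frames

From now on $F(u)=-|u|^2u$ and $p=3$. Working **in frame $j$** means replacing $u$ by the solution
$$e^{-i(v_j\cdot x/2+|v_j|^2t/4)}u(t,x+v_jt)$$
and translating all cores by $-v_jt$. All previous estimates persist, and now $v_j=0$.

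**Proposition 5.1.** *Theorem 1(a) holds. Consequently there is $C_1'=C_1'(E)$ such that, in frame $j$, for each $\ell\ge1$ and all $s,t$ sufficiently large depending on $\ell$,*

$$d_H(S_j(s),S_j(t))\le C_1'\ell+\frac{|s-t|}{1000\,\ell}. \tag{5.1}$$

*Proof.* Estimate (5.1) follows from (a) and the triangle inequality, with $\sqrt T$ a large multiple of $\ell$.

Fix a set $\mathcal E$ of $2J+3$ unit vectors, any three of which are independent. Rotate it so that $e\cdot(v_i-v_j)\ne0$ for $e\in\mathcal E$ and $i\ne j$. There is $c_0=c_0(J)\in(0,1)$ such that, for each $z$, at most two $e\in\mathcal E$ have $|e\cdot z|<c_0|z|$. So for every $x$ there are three $e\in\mathcal E$ with

$$|e\cdot(x-q)|\ge c_0|x-q|\quad\text{for all }q\in S_j(t). \tag{5.2}$$

For each frame $j$ and each $e\in\mathcal E$, subtract a multiple of $t$ from $H$ so that $H(t,0)=o(t)$. Let $\omega(T)$ be the supremum of
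$$\limsup_i|H(t_i+s_i,\beta_i)-H(t_i,\beta_i)|$$
over $j$, $e$ and all sequences with $t_i\to\infty$, $\beta_i=o(t_i)$ and $0\le s_i\le T$. Apply (4.4) with $\sigma=0$, taking $s'\to\infty$ in the first inequality and $s'=t$ in the second. This gives $\omega(T)\lesssim T^{2/3}$ for $T\ge1$.

Also define
$$Z(R,T)=\limsup_{t\to\infty}\int_t^{t+T}\mathcal N(s,R)\,ds.$$
It is subadditive in $T$, and $Z(R,T)\lesssim T/R$ by (4.3). Thus the statement

$$Z(R,R^\gamma)\lesssim R^{2-\gamma}\quad\text{for all }R\ge1 \tag{$Z_\gamma$}$$

holds for $\gamma=3/2$. Assume it for some $\gamma\in[3/2,2]$.

*Step 1: $\omega(T)\lesssim T^{1/\gamma}$ for $T\ge1$.* Apply Lemma 4.1 with $R=T^{1/\gamma}$ on $[t,t+2T]$ and on $[t+s-2T,t+s]$. For large $t$ the error is $O(R)$. The two chords bound $H(t+s,\beta)-H(t,\beta)$ from above and below, and give
$$\omega(T)\le\tfrac12\omega(2T)+CT^{1/\gamma}.$$
Iterate, using $2^{-i}\omega(2^iT)\to0$.

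*Step 2: in frame $j$ and for large $t$, the set $S_j$ moves by $O(1+\omega(T))$ during $[t,t+T]$.* Let $W=C(1+\omega(T))$ with $C$ large. Let $\beta=e\cdot q$, where $q\in S_j(s)$ and $s\in[t,t+T]$. The quantity
$$\int(1-|e\cdot x-\beta|/W)_+|u|^2dx$$
is at least $\mathfrak m_0/2$ at time $s$. By (4.1) it is at least $\mathfrak m_0/4$ at time $t$. The total mass is bounded, so all such $\beta$ lie in $O(1)$ intervals of length $4W$.

By (3.1), each core at one time of $[t,t+T]$ is joined to a core at any other such time by a chain of cores with steps $O(1)$. The projection of this chain on $e$ therefore has diameter $O(W)$. Using three independent directions proves the claim.

*Step 3: an improved bound on shells.* We claim that

$$\limsup_{t\to\infty}\int_t^{t+R^\gamma}\!\!\int_{R\le d\le2R}|u|^4\lesssim R^{5/3-\gamma}. \tag{5.3}$$

We may take $R$ large. Put $\varrho=c_0R/10$ and $T=cR^\gamma$. By Steps 1 and 2, for small $c$ the cluster $S_j$ moves by less than $\varrho$ during $[t-T,t+2T]$.

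During $[t,t+T]$, the shell around this cluster is covered by $O(1)$ fixed balls $B=B(x_0,\varrho/2)$ with $R/2\le d(t,x_0)\le3R$. Let $e$ be one of the three directions given by (5.2) at $x_0$. The slab $|e\cdot(x-x_0)|\le\varrho$ lies in $\{d\ge\varrho\}$ throughout $[t-T,t+2T]$. For the other clusters this follows from the choice of $\mathcal E$.

Multiply (4.2), with $\sigma=0$ and width $\varrho$, by a time cutoff at scale $T$, and integrate by parts twice in time. Summing over the three directions gives
$$\int_t^{t+T}\!\!\int_B|\nabla u|^2\lesssim\frac{R\,\omega(3T)}T+\frac T{R^2}+Z(\varrho,3T)+o(1)\lesssim R^{2-\gamma}.$$
By Sobolev's inequality, (2.2) and (3.2),
$$\int_B|u|^4\le\|u\|_{L^3(B)}^2\|u\|_{L^6(B)}^2\lesssim\big(R^{-1/3}+h_1^{2/3}\big)\big(\|\nabla u\|_{L^2(B)}^2+R^{-2}\big).$$
The $h_1$ term contributes $o(1)$ on an interval of fixed length. This proves (5.3).

*Step 4: iteration.* Let $\gamma\in\{\frac32,\frac53,\frac{11}6\}$, $\gamma'=\gamma+\frac16$ and $T=R^{\gamma'}$. Sum (5.3) over the radii $R'=2^iR\le T$, and use $Z(T,T)\lesssim1$:
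$$Z(R,T)\lesssim1+\sum_{R'}(1+TR'^{-\gamma})R'^{\,5/3-\gamma}\lesssim R^{2-\gamma'}+\sum_{R'}R'^{\,5/3-\gamma}.$$
In the three cases the last sum is $O(R^{5/18})$, $O(\log 2R)$ and $O(1)$. Each is $O(R^{2-\gamma'})$. So $(Z_2)$ holds, and Steps 1 and 2 give Theorem 1(a). ∎

## 6. Local regularity

For dyadic $N$ put $G_N=F(u)-F(P_{\le N/16}u)$. The subtracted term has Fourier support in $|\xi|\le3N/8$, and

$$|G_N|\lesssim\big(|u|^2+|P_{\le N/16}u|^2\big)|P_{>N/16}u|. \tag{6.1}$$

**Lemma 6.1.** *For each $K$ there are functions $g_N\ge0$ with $\sum_{N\ge1}\|g_N\|_{L^2}^2<\infty$ such that, for dyadic $N\ge1$,*

$$\|P_Nu(t)\|_Y+\|P_NF(u(t))\|_{6/5}\le C_KN^{-K}+N^{-1}g_N(t). \tag{6.2}$$

*Proof.* We may assume $N\ge16$. Let $z(t)=\|P_{>N/16}u(t)\|_Y$, extended by zero to $t<0$. We have $P_NF(u)=P_NG_N$. Hölder's inequality on unit cubes gives
$$\|G_N\|_{L^1\cap L^{4/3}}\lesssim z,\qquad\|fP_{>N/16}u\|_2\lesssim\|f\|_{H^1}z.$$
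So it suffices to bound $\|P_Nu\|_Y$.

If $|I|\le1$, then $\|F(u)\|_{L^1(I;H^1)}\lesssim1$. Duhamel's formula and (2.1) give
$$\|f\,e^{is\Delta}P_N\phi\|_{L^2(I\times\mathbb R^3)}\lesssim N^{-1/4}\|\phi\|_2\qquad\text{for }f=u,\ P_{\le N/16}u.$$
By (6.1) and duality,
$$\Big\|\int_Ie^{-is\Delta}P_NG_N\,ds\Big\|_2\lesssim N^{-1/4}\|z\|_{L^2(I)}.$$

Put $A=N^{1/12}$ and consider Duhamel's formula for $P_Nu(t)$. The part with $1/A\le t-s\le A$ is $O(N^{-1/4}A^{1/2}\|z\|_{L^2(t-A,t)})$ in $L^2$. By dispersion it is $O(A\|z\|_{L^2(t-A,t)})$ in $L^\infty$. Interpolate to $L^4$, and use dispersion on the other two parts:
$$\begin{aligned}\|P_Nu(t)\|_Y\lesssim{}&\|e^{it\Delta}P_Nu(0)\|_6+\int_0^{1/A}\tau^{-3/4}z(t-\tau)\,d\tau\\&+N^{-1/8}A^{3/4}\|z\|_{L^2(t-A,t)}+\int_A^\infty\tau^{-3/2}z(t-\tau)\,d\tau.\end{aligned}$$
The first term has the form $N^{-1}g_N$, by Strichartz. The others define a monotone sublinear operator of $z$ with norm $O(N^{-1/48})$ on both $L^2_t$ and $L^\infty_t$.

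Suppose the claim holds with some exponent $K>0$. Then
$$z\lesssim N^{-K}+N^{-1}\sum_{M\ge N/8}(N/M)g_M,$$
and the last sum is again in $\ell^2_NL^2_t$. So the claim holds with $K+1/48$. Bernstein's inequality starts the induction at $K=1/4$. ∎

From now on, $h$ denotes a nonnegative function in $L^2(0,\infty)+L^3(0,\infty)$ that may change from line to line. This class contains $\langle t\rangle^{-2/5}$ and is stable under convolution with integrable kernels.

Since $\|P_Nu\|_\infty\lesssim N^{3/4}\|P_Nu\|_Y$, Lemma 6.1 gives

$$\|P_{>N}u(t)\|_\infty\le C_KN^{-K}+h(t)\qquad(N\ge\tfrac12), \tag{6.3}$$

with $h$ independent of $N$.

## 7. Decay away from the cores

Work in frame $j$. Let $\varepsilon_0=\frac1{10}\min(1,\min_{i\ne l}|v_i-v_l|)$. For large $t$ and $|x|\le4\varepsilon_0t$, the nearest core belongs to $S_j(t)$.

Put $u_\lambda=P_\lambda u$ for dyadic $\lambda<1$, and $u_1=P_{>1/2}u$. In this section, $h$ and the meaning of "large $t$" may depend on $u$, $\lambda$ and the exponents. They never depend on $x$, $R$, $N$ or $\Lambda$. **Implicit constants are independent of $u$ and $\lambda$.**

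**Proposition 7.1.** *The following statement $\mathrm D(\gamma)$ holds for $\gamma=3/2$. For all $K,\delta>0$ and all dyadic $\lambda\le1$,*

$$|u_\lambda(t,x)|\lesssim_{K,\delta}\lambda^\gamma R^{-K}+R^\delta h(t)\quad\text{if }R\ge1,\ |x|\le2\varepsilon_0t,\ d(t,x)\ge R/\lambda. \tag{7.1}$$

We first record two crude bounds. By Bernstein's inequality and (6.3),

$$\|u_\lambda(t)\|_\infty\lesssim\lambda^{3/2}+h(t). \tag{7.2}$$

So we may always assume that $t$ is large, and that $R$ (or $\Lambda$ below) exceeds a large constant. By (3.2), (6.3) and the decay of the Littlewood–Paley kernels, for every dyadic $N\ge1$,

$$|u_\lambda(t,x)|\lesssim_MN\big(R^{-1/2}+h(t)\big)+\lambda^{3/2}N^{-M}\quad\text{if }d(t,x)\ge R/\lambda. \tag{7.3}$$

### 7.1 Neighbourhoods adapted to the gaps

For $\Lambda\ge2$ put $\Lambda_n=\Lambda^{10^{n-1}}$, so that $\Lambda_{n+1}=\Lambda_n^{10}$. Fix $\ell\ge1$. The **type** of a core $q\in S_j(s')$ is the least $n\ge1$ such that $\bar B(q,\ell\Lambda_{n+1})$ contains at most $n$ points of $S_j(s')$.

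The type is at most $J$ and is nondecreasing in $\ell$. By minimality, $\bar B(q,\ell\Lambda_n)$ contains at least $n$ points. Hence

$$q'\in S_j(s'),\quad|q'-q|\le\ell\Lambda_{n+1}\quad\Longrightarrow\quad|q'-q|\le\ell\Lambda_n. \tag{7.4}$$

For a core of type $n$ define the spacetime boxes
$$Q_c(s',q)=\{(s,y):|y-q|+|s-s'|/\ell<c\,\ell\Lambda_n\}.$$
Let $X(\ell)$ be the union of all the boxes $Q_1$. By monotonicity of the type, $X(c\ell)$ contains all the boxes $Q_c$ when $c\ge1$.

Estimate (5.1) gives the following fact.

**(V)** If $\Lambda\ge C_1'$, $s\ge\Lambda_J^{100}$, and $s$ is large depending on $\ell$, then the time-$s$ slices of the boxes $Q_3$ of type $n$ lie at distance less than $5\ell\Lambda_n$ from $S_j(s)$. Their union therefore has volume $O((\ell\Lambda_n)^3)$.

Let $\mathrm C(\gamma,k)$ be the following statement. There is $A=A(\gamma,k)\ge1$ such that, for every $\delta>0$ and dyadic $\lambda\le1$,
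$$|u_\lambda(t,x)|\lesssim_{k,\delta}\lambda^\gamma\Lambda^{-k}+\Lambda^\delta h(t)$$
whenever $\Lambda\ge2$, $t\ge A\Lambda_J^{100}$, $|x|\le2\varepsilon_0t$ and $(t,x)\notin X(A/\lambda)$.

If $\mathrm C(\gamma,k)$ holds for all $k$, then $\mathrm D(\gamma)$ holds. Indeed, we may assume $K\ge100$. If $R\le t^{1/200}$, take $k=10^JK$, choose $\Lambda$ with $5A\Lambda_J=R$, and use (V). For larger $R$, apply this case with $t^{1/200}$ in place of $R$, and absorb $t^{-K/200}$ into $h$.

The statement $\mathrm C(3/2,0)$ is (7.2). Taking $N$ to be a small power of $\Lambda$ in (7.3) gives the bound $\Lambda^{-1/4}+\Lambda^\delta h$. Its geometric mean with (7.2), taken on the terms without $h$, gives $\mathrm C(3/4,1/8)$. So Proposition 7.1 follows from the next lemma.

**Lemma 7.2.** *The implication $\mathrm C(\gamma,k)\Rightarrow\mathrm C(\gamma,k+\frac1{80})$ holds in each of these cases:*

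1. *$\gamma=3/4$ and $k\ge1/8$;*
2. *$\gamma=3/2$, $k\ge0$, and $\mathrm D(3/4)$ holds.*

### 7.2 Proof of Lemma 7.2

Let $A$ be the constant in the hypothesis, and form the boxes with $\ell=8A/\lambda$. We prove the conclusion with $A'=8\cdot10^4A$. So the point $(t,x)$ lies in none of the boxes $Q_{10^4}$.

Given $\delta$, put $\delta'=\min(\delta,1)/1000$. Let $N$ be the largest dyadic number not exceeding $\Lambda^{\delta'}$. Below, $M$ is arbitrarily large.

If $|x|\ge\varepsilon_0t$, the conclusion follows from (7.3) with $R=\lambda\varepsilon_0t/2$. So assume $|x|\le\varepsilon_0t$. Put $\Pi=P_\lambda$ if $\lambda<1$, and $\Pi=P_{\le N}-P_{\le1/2}$ if $\lambda=1$. By (6.3) it suffices to estimate $\Pi u(t,x)$.

**Step 1: test waves.** Let $q_0$ be a nearest core to $x$ at time $t$, and let $\theta=(q_0-x)/|q_0-x|$. With a smooth angular partition of unity, write the symbol of $\Pi$ as $m_++m_-$, where $m_\pm$ is supported in $\{\pm\theta\cdot\xi\le|\xi|/2\}$.

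Write $z=y-x$ and $\tau=s-t$. For $0\le\pm\tau\le t^{9/10}$ define the free wave
$$\Psi(s,y)=\Psi_\pm(s,y)=(2\pi)^{-3}\int e^{i(z\cdot\xi-\tau|\xi|^2)}m_\pm(\xi)\,d\xi.$$
Then $\Pi u(t,x)=\sum_\pm\langle u(t),\Psi_\pm(t)\rangle$. Put $\Psi^*=|\Psi|+\lambda^{-1}|\nabla\Psi|$. Summing the standard bounds over dyadic frequencies gives

$$\Psi^*\lesssim N^4\lambda^3\langle\lambda^2\tau\rangle^{-3/2},\qquad\|\Psi(s)\|_2\lesssim(N\lambda)^{3/2},\qquad\|\Psi(t)\|_1\lesssim N. \tag{7.5}$$

On the support of $m_\pm$ we have $|z-2\tau\xi|\gtrsim|z|+|\tau\xi|$ in each of the following cases:

* (i) $|z|\le\lambda|\tau|/4$;
* (ii) $|z|\ge16N\lambda|\tau|$;
* (iii) the angle between $z$ and $\theta$ is at most $\pi/6$.

In these cases non-stationary phase gives

$$\Psi^*\lesssim\lambda^3(\lambda|z|+\lambda^2|\tau|)^{-M}. \tag{7.6}$$

**Step 2: the test waves are small on the boxes.** We claim that on every box $Q_3(s',q)$ of type $n$,

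$$\Psi^*\lesssim N^4\lambda^3\Lambda_n^{-27/8}\langle\lambda^2\tau\rangle^{-9/8}. \tag{7.7}$$

If $\lambda^2|\tau|\ge\Lambda_n^9$, this follows from (7.5). Suppose instead that $\lambda^2|\tau|<\Lambda_n^9$, and put $\varrho=\ell\Lambda_n$. Since $(t,x)\notin Q_{10^4}(s',q)$,

$$|z|+|\tau|/\ell\ge(10^4-3)\varrho. \tag{7.8}$$

In particular $\lambda|z|+\lambda^2|\tau|\ge\Lambda_n$. By (7.6), it suffices to show that one of (i)–(iii) holds.

Suppose (i) and (ii) fail. The failure of (i) gives $|\tau|/\ell\le|z|$, so $\varrho\le|z|/1000$ by (7.8). The failure of (ii) gives
$$4|z|\le64N\Lambda_n^9/\lambda\le\ell\Lambda_{n+1}.$$
By (5.1),
$$d_H(S_j(s'),S_j(t))\le C_1'\ell+(|z|+3\varrho)/1000\le|z|/100.$$

So some core at time $t$ lies within $|z|/100+3\varrho$ of $y$. Hence $|q_0-x|\le2|z|$. Choose $q'\in S_j(s')$ within $|z|/100$ of $q_0$. Then $|q'-q|\le4|z|\le\ell\Lambda_{n+1}$, and the gap property (7.4) forces $|q'-q|\le\varrho$. Therefore $|q_0-y|\le|z|/10$, which gives (iii). This proves (7.7).

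**Step 3: Duhamel's formula outside the boxes.** Mollify the indicator of $\bigcup Q_2$ with a rescaled bump supported in $\{|y|+|s|/\ell<\ell\Lambda\}$, and call the result $1-\zeta$. Then $\zeta=0$ on $X(\ell)$, and $\zeta=1$ outside $\bigcup Q_3$. We have

$$\frac d{ds}\langle u,\zeta\Psi\rangle=-i\langle F(u),\zeta\Psi\rangle+i\langle u,\mathcal L(\zeta\Psi)\rangle,\qquad\mathcal L(\zeta\Psi)=(\mathcal L\zeta)\Psi+2\nabla\zeta\cdot\nabla\Psi. \tag{7.9}$$

Integrate from $t$ to $t\pm t^{9/10}$.

At $s=t$, removing $\zeta$ costs $O(\lambda^{3/2}\Lambda^{-M})$, by (7.6) and (7.8). At the other endpoint, removing $\zeta$ costs $O_\lambda(t^{-1})$, by (V) and (7.5). The remaining term at that endpoint is $O(N(h_0(t)+t^{-9/20}))$, by (2.5). All these errors are acceptable.

Next we localize in frequency. Let $f$ be any of $1-\zeta$, $\lambda^{-1}\nabla\zeta$ and $\lambda^{-2}\mathcal L\zeta$. Then $|\nabla^lf|\lesssim(\lambda/\Lambda)^l$ for every $l$, and $f(s)$ is supported on a set of volume $O((\Lambda_J/\lambda)^3)$. Hence
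$$\|P_{>\lambda/64}f\|_\infty+\lambda^{3/2}\|P_{>\lambda/64}f\|_2\lesssim\Lambda^{-M}.$$
Multiplication by $P_{\le\lambda/64}f$ moves frequencies by at most $\lambda/32$. Also $\|F(P_{\le\lambda/16}u)\|_1\lesssim\lambda^{3/2}$. By (7.5), we may therefore make two replacements on the right of (7.9), at a total integrated cost $O(N^4\lambda^{3/2}\Lambda^{-M})$:

* replace $F(u)$ by $G_\lambda$ in the first term;
* replace $u$ by $\tilde u=\sum_{\lambda/4\le\mu\le\min(4\lambda,1)}u_\mu$ in the second.

Let $\Omega_s=\{y:|y|\le2\varepsilon_0s,\ (s,y)\notin X(\ell)\}$. Since $s\ge t/2$, the hypothesis $\mathrm C(\gamma,k)$ applies on $\Omega_s$ to every $u_\mu$ with $\mu\ge\lambda/8$. We use it with $\delta'$ in place of $\delta$.

**Step 4: the commutator term.** Use (V) and (7.7), and sum over the at most $J$ types:
$$\begin{aligned}\int|\langle\tilde u,\mathcal L(\zeta\Psi)\rangle|\,ds&\lesssim N^4\Lambda^{-3/8}\int\lambda^2\langle\lambda^2\tau\rangle^{-9/8}\big(\lambda^\gamma\Lambda^{-k}+\Lambda^{\delta'}h(s)\big)ds\\&\lesssim\lambda^\gamma\Lambda^{-k-1/80}+\Lambda^\delta h(t).\end{aligned}$$

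**Step 5: the nonlinear term.** The region $|y|>2\varepsilon_0s$ falls under (ii), and its contribution is absorbed into $h$.

On $\Omega_s$ we have $d\ge\ell\Lambda$. By (3.2), both $u$ and $P_{\le\lambda/16}u$ have $Y(\Omega_s)$ norm $O(\epsilon(s))$, where
$$\epsilon(s)=\min\big(1,\Lambda^{-1/2}+h_1(s)\big).$$
By (2.2), their squares have $L^{12/11}(\Omega_s)$ norm $O(\epsilon^{1/6})$. By (7.5), $\|\Psi\|_{12}\lesssim N^4\lambda^{11/4}\langle\lambda^2\tau\rangle^{-5/4}$. So (6.1) bounds the contribution of $\Omega_s$ by

$$CN^4\lambda^{3/4}\int\lambda^2\langle\lambda^2\tau\rangle^{-5/4}\epsilon(s)^{1/6}a(s)\,ds,\qquad a(s)=\sum_{\lambda/8\le\mu\le1}\|u_\mu(s)\|_{L^\infty(\Omega_s)}. \tag{7.10}$$

In case 1, the hypothesis gives $a\lesssim\Lambda^{-k}+\Lambda^{\delta'}h$. Young's inequality gives $h_1^{1/6}\Lambda^{-k}\le h_1+\Lambda^{-6k/5}$. Since $k\ge1/8$,
$$\epsilon^{1/6}a\lesssim\Lambda^{-k-1/40}+\Lambda^{\delta'}h.$$

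In case 2, apply $\mathrm D(3/4)$ to $u_\mu$ with $R=8\mu\Lambda/\lambda$. This gives
$$a\lesssim\sum_{\mu\ge\lambda/8}\mu^{3/4}(\mu\Lambda/\lambda)^{-M}+\Lambda^{\delta'}h\lesssim\lambda^{3/4}\Lambda^{-M}+\Lambda^{\delta'}h.$$

In both cases (7.10) is $O(\lambda^\gamma\Lambda^{-k-1/80}+\Lambda^\delta h(t))$. This proves Lemma 7.2 and Proposition 7.1. ∎

## 8. Energy away from the cores

In this section constants may depend on $u$. Fix an observation time $t$ and a large $R$, and put
$$\rho(s)=R+\langle s-t\rangle^{1/100}.$$
Let $\zeta$ now be the indicator of $\{d\ge2\rho\}$, mollified at unit scale in spacetime. By (3.1), $\zeta=0$ where $d\le\rho$, and $\zeta=1$ where $d\ge3\rho$. Its derivatives are bounded.

Let $m(D)$ be one of the following multipliers:

* a fixed multiplier in frame $j$ with $m\in C_c^\infty(\mathbb R^3\setminus0)$, in which case we set $N=1$;
* the operator $P_N$ of the original frame, with $N$ large.

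In frame $j$, either symbol vanishes on some ball $|\xi|\le\lambda$, with $\lambda\le1$ independent of $N$. Hence $m(D)u=m(D)P_{>\lambda/16}u$ and $m(D)F(u)=m(D)G_\lambda$.

Let $\Omega=\{|x|\le\varepsilon_0s,\ d\ge\rho\}$. Use Proposition 7.1 with $\delta=1$, together with (6.1), (7.2) and the rapid decay of the kernel of $m(D)$. For every $K$ this gives
$$\|m(D)F(u)\|_{L^1(\Omega)}+\|m(D)u\|_{L^\infty(\Omega)}+N^{-1}\|\nabla m(D)u\|_{L^\infty(\Omega)}\lesssim\rho^{-K}+\rho h(s).$$
The derivatives of $\zeta$ are supported on a set of volume $O(\rho^3)$. Therefore

$$\|\mathcal L(\zeta m(D)u)(s)\|_{L^1(|x|\le\varepsilon_0s)}\lesssim N\big(\rho^{-100}+\rho^4h(s)\big). \tag{8.1}$$

The left side is also trivially $O(\rho^{3/2})$. So we may take $h\in L^3\cap L^\infty$, independent of $N$, $t$ and $R$. For fixed $m$, the same bound holds with $w$ in place of $u$, since $h_0\in L^2$.

For a source $G$, let $I_+$ and $I_-$ be its Duhamel contributions at time $t$ from the future and the past. If $s'<t<s$, then $|s-s'|^{-3/2}\le|s-t|^{-3/4}|s'-t|^{-3/4}$. So the dispersive estimate gives

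$$|\langle I_+,I_-\rangle|\lesssim\Big(\int|s-t|^{-3/4}\|G(s)\|_1\,ds\Big)^2. \tag{8.2}$$

If $f=a_++I_+=a_-+I_-$ in $L^2$, then

$$\|f\|_2^2=\langle I_+,I_-\rangle+\langle f,a_-\rangle+\langle a_+,f\rangle-\langle a_+,a_-\rangle. \tag{8.3}$$

**Lemma 8.1.** $\displaystyle\lim_{N\to\infty}\sup_{t\ge0}\|P_{>N}u(t)\|_{H^1}=0$.

*Proof.* Fix $R$ and take $m(D)=P_N$. Outside the cones $|x-v_js|\le\varepsilon_0s$, estimates (2.3) and (3.2) bound the $L^1$ norm of $P_NF(u)$ by $h(s)$. So (8.1) holds with the norm taken over $\mathbb R^3$. This includes the case of no cores, where $\zeta=1$.

Let $\vartheta(s)=\varphi(|s-t|/N^{100})$ and
$$W=\vartheta P_Nu+(1-\vartheta)\zeta P_Nu.$$
Then $W(t)=P_Nu(t)$ and $\|W(0)\|_2\le\|P_Nu(0)\|_2$. Also $e^{-is\Delta}W(s)\rightharpoonup P_Nu_+$, since $\|(1-\zeta)P_Nu\|_1\lesssim\rho^{3/2}=o(s^{3/2})$. We have
$$\mathcal LW=\vartheta P_NF(u)+i\vartheta'(1-\zeta)P_Nu+G,\qquad G=(1-\vartheta)\mathcal L(\zeta P_Nu).$$

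Use (6.2) with $K=60$. The first source has $L^2_tL^{6/5}_x$ norm $O(N^{-2}+N^{-1}\|g_N\|_2)$. On the support of the second, $\rho\lesssim N$, so $\|(1-\zeta)P_Nu\|_2\lesssim N^{3/2}\|P_Nu\|_Y$. Averaging (6.2) over an interval of length $N^{100}$ shows that the second source has $L^1_tL^2_x$ norm $O(N^{-2})$.

The source $G$ is supported where $|s-t|\ge N^{100}$. By (8.1), (8.2) and Hölder's inequality,
$$|\langle I_+,I_-\rangle|\lesssim\Big(N\int_{|\tau|\ge N^{100}}|\tau|^{-3/4}\big(|\tau|^{-1}+|\tau|^{1/25}h(t+\tau)\big)d\tau\Big)^2\lesssim N^{-6}.$$

Apply (8.3) to Duhamel's formulas from $0$ and from $+\infty$, placing the data and the first two sources in $a_\pm$. Uniformly in $t$,
$$N^2\|P_Nu(t)\|_2^2\lesssim N^2\|P_Nu(0)\|_2^2+N^2\|P_Nu_+\|_2^2+\|g_N\|_2^2+N^{-2}.$$
The right side is summable in $N$. ∎

**Lemma 8.2.** *In frame $j$,*
$$\lim_{R\to\infty}\limsup_{t\to\infty}\|\nabla w(t)\|_{L^2(|x|\le\varepsilon_0t/4,\ d\ge R)}=0.$$

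*Proof.* We have $\|\nabla P_{\le\lambda}w\|_2\lesssim\lambda$, and Lemma 8.1 controls high frequencies. So it suffices to prove the statement with $m(D)w$ in place of $\nabla w$, for a fixed $m\in C_c^\infty(\mathbb R^3\setminus0)$.

Let $\chi(x)=\varphi(4x/(\varepsilon_0t))$, and put $W(s)=\chi\zeta m(D)w(s)$ for $s\in[t/2,3t/2]$. For large $t$,
$$\mathcal LW=G+[\Delta,\chi]m(D)w,\qquad G=\chi\mathcal L(\zeta m(D)w).$$
By Theorem 2, the commutator is $o(1/t)$ in $L^2$, uniformly in $s$. Theorem 2 also gives, for each fixed small $\sigma>0$,
$$W(s)=m(D)\big(1_{|x|\le\sigma t}w(s)\big)-\chi(1-\zeta)m(D)w(s)+o_{L^2}(1).$$
The second term is supported in $|x|\le\sigma t$ and has $L^1$ norm $O_R(t^{3/200})$.

It follows that for distinct $s,s'\in\{t/2,t,3t/2\}$,
$$\langle e^{-is\Delta}W(s),e^{-is'\Delta}W(s')\rangle\to0.$$
Indeed, the pairing of the two second terms tends to zero by dispersion. Every pairing involving a first term tends to zero by non-stationary phase, provided $4\sigma<\operatorname{dist}(0,\operatorname{supp}m)$.

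Apply (8.3) to Duhamel's formulas from $t/2$ and $3t/2$. By (8.1) and (8.2),
$$\|W(t)\|_2\lesssim\int|s-t|^{-3/4}\big(\rho^{-100}+\rho^4h(s)\big)ds+o(1).$$
The term containing $h$ tends to zero as $t\to\infty$, because its kernel lies in $L^1+L^{3/2}$ and $h\in L^3\cap L^\infty$. The other term tends to zero as $R\to\infty$, uniformly in $t$. Finally, $W(t)=m(D)w(t)$ where $|x|\le\varepsilon_0t/4$ and $d\ge3(R+1)$. ∎

## 9. Proof of Theorem 1

Part (a) is Proposition 5.1. In frame $j$, put $w_j=\varphi(8x/(\varepsilon_0t))w$. Return these pieces to the original frame and subtract them from $w$. The remainder tends to zero in $L^2$ by Theorem 2, and hence in $H^1$ by Lemma 8.1. It remains to split each $w_j$ in its own frame.

For dyadic $N\ge1$ define
$$\chi_N(t,x)=1-\prod_{q\in S_j(t)}\Big(1-\varphi\Big(\frac{x-q}N\Big)\Big),\qquad b^N=\chi_NP_{\le N}u.$$
Then $|\nabla^k\chi_N|\lesssim_kN^{-k}$ and $\|b^N\|_{H^1}\lesssim1$. For large $t$,
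$$w_j-b^N=(1-\chi_N)w_j+\chi_NP_{>N}u-\chi_Ne^{it\Delta}u_+.$$
The last term tends to zero in $H^1$, because the support of $\chi_N$ has bounded volume. Lemmas 8.1 and 8.2 now give

$$\lim_{N\to\infty}\limsup_{t\to\infty}\|\nabla(w_j-b^N)(t)\|_2=0. \tag{9.1}$$

We claim that, with a constant depending only on $E$ and $k$,

$$\limsup_{t\to\infty}\ \sup_{\operatorname{dist}(x,S_j(t))\le2N}\langle d(t,x)\rangle^{3/2+k}|\nabla^kP_{\le N}u(t,x)|\lesssim_k1. \tag{9.2}$$

Take points $(t_i,x_i)$ in this region with $t_i\to\infty$. Pass to a subsequence so that $d(t_i,x_i)\to d_*$ and $u(t_i,x_i+\cdot)\rightharpoonup U$ in $H^1$.

For any one of our error functions $h$ or $g_M$, we can choose times $s_i$ with $s_i-t_i\to0$ at which it tends to zero. The weak limit is unchanged, because $u$ is Lipschitz in $H^{-1}$. By (3.1), distances to the cores change by $O(1)$. So Lemma 6.1, Proposition 7.1 and (7.2) give, for every $K$,
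$$\|P_MU\|_\infty\lesssim_KM^{-K}\quad(M\ge1),\qquad\|U_\lambda\|_{L^\infty(B(0,d_*/2))}\lesssim_K\lambda^{3/2}\langle\lambda d_*\rangle^{-K}.$$
Also $\|U_\lambda\|_\infty\lesssim\lambda^{3/2}$. Convolving with derivatives of the Littlewood–Paley kernels gives
$$|\nabla^kU_\lambda(0)|\lesssim\lambda^{3/2+k}\langle\lambda d_*\rangle^{-K}\quad(\lambda<1),$$
$$|\nabla^kP_MU_1(0)|\lesssim M^k\min\big(M^{-K},\langle d_*\rangle^{-K}\big)\quad(M\ge\tfrac12).$$
Since $P_{\le N}U=\sum_{\lambda<1}U_\lambda+P_{\le N}U_1$, summing yields
$$|\nabla^kP_{\le N}U(0)|\lesssim_k\langle d_*\rangle^{-3/2-k}.$$
As $\nabla^kP_{\le N}u(t_i,x_i)\to\nabla^kP_{\le N}U(0)$, this proves (9.2).

Choose $T_N\uparrow\infty$ so that two conditions hold for all $t\ge T_N$:

* the norm in (9.1) exceeds its upper limit in $t$ by at most $1/N$;
* for each $k\le N$, the supremum in (9.2) exceeds its upper limit by at most $1$.

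Set $b_j(t)=b^N(t)$ for $T_N\le t<T_{2N}$, and $r_j=w_j-b_j$. Then (c) holds.

For $k\le N$, Leibniz's rule gives (b). For $k>N$, Bernstein's inequality and the support of $\chi_N$ give (b) with a constant depending on $E$, $k$ and $N$. Since $N<k$, that constant is bounded in terms of $E$ and $k$.

Finally, undo the Galilean transformations and absorb the phases $e^{-i|v_j|^2t/4}$ into $b_j$ and $r_j$. ∎
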